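# WEYL-HEISENBERG FRAMES ON ALMOST EVERY LATTICE: A CONVERSE TO THE DENSITY THEOREM

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $g\neq0$ be any function such that $g$ and $\hat g$ decay exponentially. We show that $g$ generates a Weyl-Heisenberg frame on almost every rotation of each lattice whose covolume is irrational and less than one. Hence, among the lattices of covolume less than one, those on which $g$ generates a frame form an open set of full measure. No positivity, symmetry or algebraic structure is required of $g$. If $g$ and $\hat g$ have Gaussian decay, the exceptional rotations have logarithmic capacity zero. Neither the irrationality assumption nor the exceptional set can be omitted.

## 1. Introduction

Whether a Weyl-Heisenberg (or Gabor) system $(E_{mb}T_{na}g)$ is a frame for $L^2(\mathbb R)$ depends on two inequalities of very different difficulty. The upper frame bound follows from mild conditions on the window $g$. Casazza, Christensen and Janssen [6] studied it in detail through the Walnut representation of the frame operator. The lower bound, on which all results about the inverse frame operator and the dual window rest, is much less well understood. By the density theorem it requires $ab\le1$, or covolume at most one for a general time-frequency lattice. A central question of the subject is to what extent this condition is also sufficient; see [15].

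Answers are known for windows with special structure. All $a,b$ with $ab<1$ work for the Gaussian [21], [25] and, by a recent theorem [9], for every continuous integrable totally positive function. On the other hand, a well localized odd window never gives a frame when $ab=(n-1)/n$ [22]. As such obstructions occur at rational densities, irrational lattices have been expected to behave better (see the discussion in [1]). This has been confirmed for classes of rational functions [5] and of compactly supported functions [4], by Faulhuber and Petersen [10] for the first Hermite function, and by Lemvig [20] for all polynomial multiples of a Gaussian. The last two results are the closest to ours. They rest on a Wronskian argument which uses the finite degree of the polynomial. For an arbitrary window, however smooth and rapidly decaying, the frame property was to our knowledge available only on sufficiently fine lattices.

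We prove that the density condition is almost surely sufficient for *every* exponentially localized window. More precisely, if $g\ne0$, if $|g(t)|+|\hat g(t)|\le Ce^{-c|t|}$, and if $\Lambda$ has irrational covolume less than one, then $g$ generates a frame on every rotation of $\Lambda$ outside a closed null set of angles (Theorem 7.1).

The idea is as follows. The rotations of the window are the boundary values of a holomorphic family of windows, indexed by $|z|<1$, whose centre is the Gaussian. The frame property fails when a matrix of Walnut type has a bounded null sequence. We also admit null sequences of exponential growth, and show that the smallest growth rate which persists as $z$ varies is a superharmonic function of $z$. Near the Gaussian this rate is at least of order $1/|z|$. No superharmonic function grows that fast, so no null sequence persists.

Section 2 collects the standard results that we use. Section 3 translates the frame property into a statement about Walnut matrices and gives the estimate near the Gaussian. In Section 4 we show, by means of determinants, that the possible growth rates form a null set. Section 5 describes the null sequences whose growth rates lie in a given interval. In Section 6 we prove the superharmonicity and dispose of the interior of the disc. In Section 7 we pass to the boundary, prove the main theorem and discuss its limits.

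## 2. Basic Tools

A family $(f_i)$ in a Hilbert space is a **frame** if $\sum_i|\langle f,f_i\rangle|^2$ is bounded above and below by positive multiples of $\|f\|^2$. It is a **Riesz sequence** if, for finite sums, $\|\sum_ic_if_i\|^2$ is bounded above and below by positive multiples of $\sum_i|c_i|^2$.

We write $E_\nu T_xg(t)=e^{2\pi i\nu t}g(t-x)$ and identify $(x,\nu)$ with $x-i\nu\in\mathbb C$. For a lattice $\Lambda\subset\mathbb C$, the **WH-system** $(g,\Lambda)$ consists of the functions $E_\nu T_xg$ with $x-i\nu\in\Lambda$. The usual system $(g,a,b)$ is the case $\Lambda=a\mathbb Z+ib\mathbb Z$. The **covolume** $\operatorname{vol}\Lambda$ is the area of a fundamental cell. The rotations of $\Lambda$ are the lattices $z\Lambda$ with $|z|=1$. We put
$$\lambda\cdot\mu=\operatorname{Re}(\bar\lambda\mu),\qquad[\lambda,\mu]=\operatorname{Im}(\bar\lambda\mu).$$

**Definition 2.1.** *A function $g$ is **exponentially localized** if $|g(t)|+|\hat g(t)|\le Ce^{-c|t|}$ for some $c,C>0$. It has **Gaussian decay** if the same holds with $t^2$ in place of $|t|$.*

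The Bargmann transform ([13], Section 3.4) maps $L^2(\mathbb R)$ unitarily onto the space of entire functions with $\int|F(w)|^2e^{-\pi|w|^2}dA(w)<\infty$. It sends the Gaussian $h_0(t)=2^{1/4}e^{-\pi t^2}$ to the constant $1$, and the Hermite function $h_n$ to a multiple of $w^n$. It turns $E_\nu T_x$ into a unimodular multiple of $W_{x-i\nu}$, where
$$W_\lambda F(w)=e^{\pi\bar\lambda w-\pi|\lambda|^2/2}F(w-\lambda).$$
We have
$$(2.1)\qquad W_\lambda W_\mu=e^{\pi i[\lambda,\mu]}W_{\lambda+\mu},\qquad\langle F,W_\lambda1\rangle=F(\lambda)e^{-\pi|\lambda|^2/2}.$$

Throughout, $F$ is the Bargmann transform of $g$, and $F_z(w)=F(zw)$. For $|z|=1$ the map $F\mapsto F_z$ is unitary and sends $W_{z\lambda}F$ to $W_\lambda F_z$. So $(g,z\Lambda)$ is a frame exactly when $(W_\lambda F_z)_{\lambda\in\Lambda}$ is one.

The number $|\langle g,E_\nu T_xh_0\rangle|$ is at most $(|g|*h_0)(x)$ and at most $(|\hat g|*h_0)(\nu)$. By (2.1), an exponentially localized $g$ therefore satisfies
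$$(2.2)\qquad|F(w)|\le Ce^{\pi|w|^2/2-2\rho|w|}\quad\text{for some }\rho>0.$$
If $g$ has Gaussian decay, then
$$(2.3)\qquad|F(w)|\le Ce^{\pi|w|^2/(2R_0^2)}\quad\text{for some }R_0>1.$$

We need three classical theorems. The first is due to Janssen [18], Ron and Shen [24], and Daubechies, Landau and Landau; see [16] for arbitrary lattices. The second is from [21], [25]. For the third see [8], Chapter VI.

**Duality Principle.** *The system $(g,\Lambda)$ is a frame if and only if $(g,\Lambda^\circ)$ is a Riesz sequence, where $\Lambda^\circ=(\operatorname{vol}\Lambda)^{-1}\Lambda$.*

**Lyubarskii-Seip-Wallstén Theorem.** *The system $(h_0,\Lambda)$ is a frame whenever $\operatorname{vol}\Lambda<1$.*

**Uniqueness of the Irrational Rotation Algebra.** *Let $\alpha$ be irrational. Any two pairs of unitaries on nonzero Hilbert spaces satisfying $V_1V_2=e^{-2\pi i\alpha}V_2V_1$ generate $C^*$-algebras which are isomorphic by a map matching the generators.*

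We also use the following facts from potential theory [19], [23]. The constant $-\infty$ counts as subharmonic. Polar sets are the sets of outer logarithmic capacity zero.

(P1) The logarithm of the norm of a holomorphic function with values in a Banach space is plurisubharmonic. A plurisubharmonic function on a tube with convex base, depending only on the base variable, is convex or identically $-\infty$.

(P2) If subharmonic functions $u_n$ on a domain are locally uniformly bounded above, then $\limsup u_n$ equals its upper semicontinuous regularization outside a polar set.

(P3) If $u\not\equiv-\infty$ is subharmonic on a domain, then $\{u=-\infty\}$ is polar. The means of $u$ over small concentric circles are finite and convex in the logarithm of the radius.

(P4) The union of a polar set and a countable set is polar. The projection of a polar set on a line has measure zero. A domain stays connected when a relatively closed polar set is removed.

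(P5) If $U,X\subset\mathbb C$ are domains and $z_0\in U$, a bounded plurisubharmonic function on $(U\setminus\{z_0\})\times X$ has a plurisubharmonic extension to $U\times X$.

## 3. Symbols and Walnut Matrices

From now on $\Gamma$ is a lattice of irrational covolume $\alpha$. A **symbol** is a function $p:\Gamma\to\mathbb C^r$. Let $\mathcal A_\rho$ be the Banach space of symbols with
$$\|p\|_\rho=\sum_{\mu\in\Gamma}|p(\mu)|e^{\rho|\mu|}<\infty.$$
A **Weyl family** is a family of unitaries $(V_\mu)_{\mu\in\Gamma}$ on a Hilbert space $\mathcal H\neq0$ such that $V_\mu V_{\mu'}=e^{-\pi i[\mu,\mu']}V_{\mu+\mu'}$. For $p\in\mathcal A_0$ we put
$$V(p)=\sum_\mu p(\mu)\otimes V_\mu:\mathcal H\to\mathcal H^r,\qquad\sigma(p)=\inf_{\|c\|=1}\|V(p)c\|.$$

The number $\sigma(p)^2$ is the bottom of the spectrum of $V(p)^*V(p)$. By the uniqueness of the irrational rotation algebra, it is the same for all Weyl families. In particular, it does not change when $p$ is multiplied by a unimodular character of $\Gamma$. Multiplying the components of $p$ by nonzero constants does not affect whether $\sigma(p)>0$. Finally,
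$$(3.1)\qquad|\sigma(p)-\sigma(q)|\le\|p-q\|_0.$$

**Definition 3.1.** *Let $p\in\mathcal A_\rho$ and let $\eta\in\mathbb C$ with $|\eta|<\rho$. Put $p^\eta(\mu)=e^{\eta\cdot\mu}p(\mu)$. We call $\eta$ **regular** for $p$ if $\sigma(p^\eta)>0$, and **singular** otherwise.*

By (3.1), regularity is an open condition on the pair $(p,\eta)$. The next proposition contains everything that we shall use about the window.

**Proposition 3.2.** *Let $\operatorname{vol}\Lambda<1$ be irrational and let $\Gamma=\Lambda^\circ$. Suppose that $F$ satisfies (2.2) and $F(0)=1$. Then there are symbols $p_z$, $|z|\le1$, with the following properties.*

*(1) For $|z|=1$, the system $(g,z\Lambda)$ is a frame if and only if $0$ is regular for $p_z$.*

*(2) The map $z\mapsto p_z$ is continuous from $\{|z|\le1\}$ to $\mathcal A_\rho$, and holomorphic from $\{|z|<1\}$ to $\mathcal A_{\rho'}$ for every $\rho'>0$. Under (2.3) it extends holomorphically, in the same sense, to $\{|z|<R_0\}$.*

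*(3) There is a $\kappa>0$ such that*
$$(3.2)\qquad\eta\text{ is regular for }p_z\text{ whenever }|z|(1+|\eta|)\le\kappa.$$

*Proof.* Choose a positive integer $n_0$ with $r=n_0^2>\alpha$, and representatives $w_1,\dots,w_r$ of $n_0^{-1}\Gamma$ modulo $\Gamma$. Since $n_0^{-1}\Gamma$ has covolume less than one, the family $(W_\gamma W_{w_j}1)_{\gamma\in\Gamma,\,j\le r}$ is a frame, say with bounds $A,B$. Define
$$(3.3)\qquad p_z(\mu)_j=\langle F_z,W_\mu W_{w_j}1\rangle=e^{-\pi i[\mu,w_j]}F(z(\mu+w_j))\,e^{-\pi|\mu+w_j|^2/2}.$$

(1) The operators $(V_\mu c)_\gamma=e^{\pi i[\gamma,\mu]}c_{\gamma-\mu}$ form a Weyl family on $\ell^2(\Gamma)$. For a finite sum $f=\sum_\mu c_\mu W_\mu F_z$, formula (2.1) gives $\langle f,W_\gamma W_{w_j}1\rangle=(V(p_z)c)_{\gamma,j}$. Hence
$$(3.4)\qquad A\|f\|^2\le\|V(p_z)c\|^2\le B\|f\|^2.$$
As $V(p_z)$ is bounded, $(W_\mu F_z)_{\mu\in\Gamma}$ is a Riesz sequence if and only if $\sigma(p_z)>0$. Now apply the Duality Principle.

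(2) Each entry of $p_z$ is an entire function of $z$. By the maximum principle, $F_z$ satisfies (2.2) with the same constants for all $|z|\le1$. Thus $|p_z(\mu)|\le C'e^{-2\rho|\mu|}$ uniformly in $z$, which gives the continuity. On compact subsets of $\{|z|<1\}$, or of $\{|z|<R_0\}$ under (2.3), we have a uniform bound $|p_z(\mu)|\le C'e^{-c'|\mu|^2}$. This gives the holomorphy.

(3) Let $\xi=\eta/\pi$ and $q_\xi(\mu)_j=\langle1,W_\mu W_{w_j-\xi}1\rangle$. Up to unimodular factors, $(W_\gamma W_{w_j-\xi}1)$ is the image of our frame under $W_{-\xi}$, so it has the bounds $A,B$. Moreover, $(W_\mu1)_{\mu\in\Gamma}$ is a Riesz sequence, because $\operatorname{vol}\Lambda<1$. The argument for (3.4) therefore gives $\sigma(q_\xi)\ge\sigma_0>0$, with $\sigma_0$ independent of $\xi$.

Completing the square in (3.3), we find
$$p_z^\eta(\mu)_j=e^{\pi|\xi|^2/2-\pi\xi\cdot w_j}\,e^{-\pi i[\mu,\xi]}\,q(\mu)_j,\qquad q(\mu)_j:=F(z(\mu+w_j))\,q_\xi(\mu)_j.$$
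The first factor is a constant for each $j$ and the second is a character. So it suffices to show that $\sigma(q)>0$.

Since $F(0)=1$, we have $|F(w)-1|\le C|w|e^{\pi|w|^2/2}$. Suppose that $\epsilon=|z|(1+|\eta|)\le1/2$, and put $\zeta=\mu+w_j-\xi$. Then $|z(\mu+w_j)|\le\epsilon(1+|\zeta|)$ and $|q_\xi(\mu)_j|=e^{-\pi|\zeta|^2/2}$. Therefore
$$\|q-q_\xi\|_0\le C\epsilon\sum_{\zeta\in n_0^{-1}\Gamma-\xi}(1+|\zeta|)\,e^{\pi(1+|\zeta|)^2/8-\pi|\zeta|^2/2}\le C'\epsilon,$$
where $C'$ does not depend on $\xi$. By (3.1), $\sigma(q)>0$ once $C'\epsilon<\sigma_0$. ∎

We now represent a general symbol $p\in\mathcal A_\rho$, $\rho>0$, by matrices on $\mathbb Z$. Choose a basis $\gamma_1,\gamma_2$ of $\Gamma$ with $[\gamma_1,\gamma_2]=\alpha$. For real $y,s$, define $\eta(y,s)\in\mathbb C$ by
$$\eta(y,s)\cdot\gamma_1=2\pi y,\qquad\eta(y,s)\cdot\gamma_2=-s,$$
and let $Q=\{(y,s):|\eta(y,s)|<\rho\}$. For complex $x$ with $(\operatorname{Im}x,s)\in Q$, put
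$$G_k(x)=\sum_jp(j\gamma_1+k\gamma_2)\,e^{\pi i\alpha jk}e^{-2\pi ijx},$$
$$(3.5)\qquad(M(x,s)c)_n=\sum_ke^{-sk}G_k(x+n\alpha)\,c_{n-k}.$$
Since (3.5) has the form of a Walnut series, we call $M(x,s)$ a **Walnut matrix**. It is $1$-periodic in $x$, and it is holomorphic in $x$ as an operator from $\ell^2(\mathbb Z)$ to $\ell^2(\mathbb Z)^r$. We write $M(x)$ for the matrix in (3.5) without the factors $e^{-sk}$.

Below, a function of $n$ also denotes the corresponding multiplication operator, and $(\tau c)_n=c_{n+1}$. Then
$$(3.6)\qquad M(x,s)=e^{-sn}M(x)e^{sn},\qquad\tau M(x,s)=M(x+\alpha,s)\tau.$$
For real $x$, the operators
$$(V^x_{j\gamma_1+k\gamma_2}c)_n=e^{-2\pi ij(x+\alpha(n-k/2))}c_{n-k}$$
form a Weyl family, and $V^x(p^{\eta(y,s)})=M(x+iy,s)$. Thus $\eta(y,s)$ is regular if and only if $M(x+iy,s)$ is bounded below on $\ell^2$ for one real $x$, or equivalently for all real $x$.

The following criterion is a version of Gröchenig's characterization of frames without inequalities [14]. We prove it with exponential weights, in the manner of Combes and Thomas.

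**Proposition 3.3.** *Let $(y,s)\in Q$. The following are equivalent:*

*(1) The point $\eta(y,s)$ is singular.*

*(2) There are a real $x$ and a sequence $c\ne0$ such that $\sup_ne^{-sn}|c_n|<\infty$ and $M(x+iy)c=0$.*

*Proof.* Replacing $p$ by $p^{\eta(y,s)}$, we may assume that $y=s=0$. For real $x$ and $m\in\mathbb Z$, let $M^{(m)}=e^{-\epsilon|n-m|}M(x)e^{\epsilon|n-m|}$. Both on $\ell^2$ and on $\ell^\infty$,
$$(3.7)\qquad\|M^{(m)}-M(x)\|\le\sum_k\|G_k\|_{L^\infty(\mathbb R)}(e^{\epsilon|k|}-1),$$
and the right side tends to $0$ with $\epsilon$.

Suppose that (1) fails. Then $M^{(0)}$ is injective on $\ell^2$ for small $\epsilon>0$. If $c$ is bounded and $M(x)c=0$, then $(e^{-\epsilon|n|}c_n)$ lies in its kernel, so $c=0$.

Suppose that (2) fails. We claim that $\|c\|_\infty\le K\|M(x)c\|_\infty$ for some $K$, all real $x$ and all bounded $c$. Otherwise there are $x_l$ and $c^l$ with $\|c^l\|_\infty=1$ and $\|M(x_l)c^l\|_\infty\to0$. By (3.6) we may arrange that $|c_0^l|\ge1/2$. Along a subsequence, $x_l$ converges modulo $1$ and $c^l$ converges pointwise. The limits satisfy (2), which proves the claim.

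By (3.7), for small $\epsilon$ we have $\|c\|_\infty\le2K\|M^{(m)}c\|_\infty$ for all $m$. Applied to $(e^{-\epsilon|n-m|}c_n)_n$, this gives
$$|c_m|^2\le4K^2\sum_ne^{-2\epsilon|n-m|}|(M(x)c)_n|^2.$$
Summing over $m$ shows that $M(x)$ is bounded below on $\ell^2$. ∎

## 4. Determinants and the Density of Regular Points

We keep $p\in\mathcal A_\rho$ and the basis of $\Gamma$ fixed. Let $(e_n)$ be the standard basis of $\ell^2(\mathbb Z)$, and put
$$D_N(x,s)=\|M(x,s)e_1\wedge\dots\wedge M(x,s)e_N\|,\qquad L_N(y,s)=\frac1N\int_0^1\log D_N(x+iy,s)\,dx.$$
The norm of a wedge product is the square root of a Gram determinant, and it is submultiplicative when the factors are split into groups. By (3.6),
$$D_{N+N'}(x,s)\le D_N(x,s)\,D_{N'}(x+N\alpha,s).$$
So $L=\lim L_N=\inf L_N$ exists in $[-\infty,\infty)$, and it is the decreasing limit of the functions $L_{2^k}$. We call $p$ **nondegenerate** if $L(0,0)>-\infty$.

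Part (2) of the next lemma is Herman's subharmonicity argument [17].

**Lemma 4.1.** *(1) The function $L$ is either finite and convex on $Q$, or identically $-\infty$. If $p$ has a regular point, then $p$ is nondegenerate.*

*(2) Let $z\mapsto p_z\in\mathcal A_\rho$ be continuous on a set $Z\subset\mathbb C$ and holomorphic in its interior. Let $\mathcal L(z)$ be the value of $L(0,0)$ for $p_z$. Then $\mathcal L$ is upper semicontinuous on $Z$ and subharmonic in the interior of $Z$.*

*Proof.* (1) Allow $s$ to be complex. By (3.6), $D_N$ does not depend on $\operatorname{Im}s$, and by (P1), $\log D_N$ is plurisubharmonic in $(x,s)$. Averaging over $\operatorname{Re}x$ and using (P1) again, we see that $L_N$, and hence $L$, is convex with values in $[-\infty,\infty)$. On an open convex set, such a function is finite everywhere or nowhere. If $\eta=\eta(y,s)$ is regular, then $D_N(x+iy,s)\ge\sigma(p^\eta)^N$, so $L(y,s)$ is finite.

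(2) By (P1), Fatou's lemma and Fubini's theorem, each $L_N(0,0)$ has the stated properties as a function of $z$. They pass to decreasing limits. ∎

Irrationality gives an upper bound at every point $x$, as in Furman's theorem [12].

**Lemma 4.2.** *Let $(\operatorname{Im}x,s)\in Q$, and let $f_n\in\ell^2(\mathbb Z)^r$ satisfy $\|f_n-M(x,s)e_n\|\to0$ as $n\to+\infty$. Then*
$$\limsup_{N\to\infty}\frac1N\log\|f_1\wedge\dots\wedge f_N\|\le L(\operatorname{Im}x,s).$$
*The corresponding statement holds for $n\to-\infty$.*

*Proof.* Fix $m\geq1$ and $\epsilon>0$. For all large $j$,
$$\|f_{jm+1}\wedge\dots\wedge f_{jm+m}\|\le\epsilon+D_m(x+jm\alpha,s).$$
Split the wedge product into such blocks and fewer than $m$ remaining vectors, whose norms are bounded. The points $jm\alpha$ are equidistributed modulo $1$, so the upper limit is at most
$$\frac1m\int_0^1\log\bigl(\epsilon+D_m(x+t,s)\bigr)\,dt.$$
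Now let $\epsilon\to0$ and then $m\to\infty$. ∎

The next theorem is a counterpart, for rectangular matrices of infinite bandwidth, of results of Avila [2] and of Avila, Jitomirskaya and Sadel [3] on analytic cocycles with complexified phase.

**Theorem 4.3.** *If $p\in\mathcal A_\rho$ is nondegenerate, then almost every $\eta$ with $|\eta|<\rho$ is regular.*

*Proof.* Fix $s$, and on the strip $\{x:(\operatorname{Im}x,s)\in Q\}$ define
$$u_N(x)=\frac1{2N+1}\log\Big\|\bigwedge_{|n|\le N}M(x,s)e_n\Big\|,\qquad u=\limsup_Nu_N.$$
The $u_N$ are subharmonic and locally uniformly bounded above. Lemma 4.2 gives $u(x+iy)\le L(y,s)$ for all real $x$, while Fatou's lemma gives $\int_0^1u(x+iy)\,dx\ge L(y,s)$. So equality holds on a dense set. Since $L$ is continuous, it is the upper semicontinuous regularization of $u$. By (P2) and (P4), for almost every $y$ we have
$$(4.1)\qquad u(x+iy)=L(y,s)\quad\text{for all real }x.$$

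We claim that if (4.1) holds and $\eta(y,s)$ is singular, then for all small $\epsilon>0$,
$$(4.2)\qquad L(y,s+\epsilon)+L(y,s-\epsilon)-2L(y,s)\ge\epsilon/2.$$
This will prove the theorem. Indeed, (4.2) means that $L$ is not differentiable at $(y,s)$. So the measurable set of singular points at which $L$ is differentiable has a null section for each $s$, and is therefore null. Being convex, $L$ is differentiable almost everywhere.

To prove (4.2), use Proposition 3.3 and (3.6) to choose a real $x$ and a bounded sequence $c$ with $c_0=1$ and $M(x+iy,s)c=0$. Take $\epsilon$ so small that $(y,s\pm\epsilon)\in Q$. For $|t|\le\epsilon$ put
$$B_t=e^{-t|n|}M(x+iy,s)e^{t|n|},$$
$$\Phi_N(t)=\Big\|\bigwedge_{|n|\le N}B_te_n\Big\|,\qquad\Psi_N(t)=\Big\|\bigwedge_{0<|n|\le N}B_te_n\Big\|.$$

For $n>0$, the vectors $B_te_n$ and $M(x+iy,s+t)e_n$ agree in all rows of nonnegative index, and the norms of their remaining parts tend to $0$ as $n\to+\infty$. Likewise $B_te_n-M(x+iy,s-t)e_n\to0$ as $n\to-\infty$. By Lemma 4.2,
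$$(4.3)\qquad\limsup_N\frac1N\log\Psi_N(\pm\epsilon)\le L(y,s+\epsilon)+L(y,s-\epsilon).$$

The sequence $(e^{-\epsilon|n|}c_n)$ lies in the kernel of the bounded operator $B_\epsilon$. Hence $B_\epsilon e_0$ is within $Ce^{-\epsilon N}$ of the span of the vectors $B_\epsilon e_n$, $0<|n|\le N$. This gives the first of the bounds
$$\Phi_N(\epsilon)\le Ce^{-\epsilon N}\Psi_N(\epsilon),\qquad\Phi_N(-\epsilon)\le C\Psi_N(-\epsilon),$$
and the second is submultiplicativity.

By the Cauchy-Binet formula, $\Phi_N(t)^2$ is the sum of the squared moduli of the maximal minors formed from the columns $|n|\le N$ of $B_t$. Each such minor is the corresponding minor of $B_0$ times $e^{kt}$, for some integer $k$. So the Cauchy-Schwarz inequality yields
$$\Phi_N(0)^2\le\Phi_N(\epsilon)\Phi_N(-\epsilon)\le C^2e^{-\epsilon N}\Psi_N(\epsilon)\Psi_N(-\epsilon).$$
Take logarithms, divide by $N$, and use (4.1) and (4.3). We obtain
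$$4L(y,s)\le-\epsilon+2L(y,s+\epsilon)+2L(y,s-\epsilon),$$
which is (4.2). ∎

## 5. Null Sequences Between Two Regular Points

A vector $v\neq0$ is called **rational** if it is orthogonal to some nonzero element of $\Gamma$. Such vectors are dense in $\mathbb C$.

In this section $z\mapsto p_z\in\mathcal A_\rho$ is continuous on a set $Z\subset\mathbb C$ and holomorphic in its interior, and $M_z$ is the Walnut matrix of $p_z$. We fix $z_0\in Z$ and a rational $v$ with $|v|<\rho$, and assume that *both $v$ and $-v$ are regular for $p_{z_0}$*.

Choose the basis of $\Gamma$ with $\gamma_1$ orthogonal to $v$. After changing the signs of both basis vectors if necessary, $v=\eta(0,\delta)$ for some $\delta>0$. Since regularity is an open condition, there are a relatively open neighbourhood $U$ of $z_0$ in $Z$ and a $\beta>0$ such that
$$(5.1)\qquad\eta(y,\pm\delta)\text{ is regular for }p_z\quad\text{if }z\in U,\ |y|<\beta.$$
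Let $X=\{x:|\operatorname{Im}x|<\beta\}$, and let $H$ be the Hilbert space of sequences with
$$\|c\|_H^2=\sum_ne^{-2\delta|n|}|c_n|^2<\infty.$$
For $(z,x)\in U\times X$, the operator $M_z(x):H\to H^r$ is bounded. It is continuous in $(z,x)$, holomorphic in $x$, and jointly holomorphic where $z$ is interior. We denote its kernel by $K(z,x)$. By (3.6),
$$(5.2)\qquad K(z,x+1)=K(z,x),\qquad K(z,x+\alpha)=\tau K(z,x).$$
Note also that $\tau$ and $\tau^{-1}$ have norm at most $e^\delta$ on $H$.

**Lemma 5.1.** *Let $(z_1,x_1)\in U\times X$. The space $K_1=K(z_1,x_1)$ is finite-dimensional. For $(z,x)$ near $(z_1,x_1)$ there are operators $J(z,x):K_1\to H$, with the same continuity and holomorphy as $M_z(x)$, such that $J(z_1,x_1)$ is the inclusion and*
$$\|c\|\le\|J(z,x)c\|\le2\|c\|,\qquad K(z,x)\subset J(z,x)K_1.$$
*In particular,*
$$(5.3)\qquad\dim K(z,x)=\dim K_1-\operatorname{rank}\bigl(M_z(x)J(z,x)\bigr).$$

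*Proof.* The operator $M_{z_1}(x_1):H\to H^r$ is unitarily equivalent to $B=e^{-\delta|n|}M_{z_1}(x_1)e^{\delta|n|}$ acting on $\ell^2$. Let $P_+$ and $P_-$ be the restrictions to $n\ge0$ and $n<0$, and put $M_\pm=M_{z_1}(x_1,\pm\delta)$. Then $P_\pm BP_\pm=P_\pm M_\pm P_\pm$.

The operators $B$ and $M_\pm$ are norm limits of band matrices, so they commute with $P_\pm$ modulo compact operators. By (5.1), $M_\pm$ has a bounded left inverse $S_\pm$. Modulo compact operators we get
$$(S_+P_++S_-P_-)B\equiv S_+M_+P_++S_-M_-P_-=I.$$
Hence $M_{z_1}(x_1)$ has finite-dimensional kernel and closed range.

Let $\Pi$ be the orthogonal projection onto this range. For $(z,x)$ near $(z_1,x_1)$, the restriction of $\Pi M_z(x)$ to $K_1^\perp$ is an isomorphism onto the range of $\Pi$. For $c\in K_1$ define
$$J(z,x)c=c-\bigl(\Pi M_z(x)|_{K_1^\perp}\bigr)^{-1}\Pi M_z(x)c.$$
The range of $J(z,x)$ is the kernel of $\Pi M_z(x)$, which contains $K(z,x)$. The second term is orthogonal to $c$ and vanishes at $(z_1,x_1)$. This gives the norm estimates. ∎

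A holomorphic one-parameter family of operators with finite-dimensional domain has constant rank in a punctured neighbourhood of each point. To see this, consider its highest exterior power which does not vanish identically.

By (5.3), for fixed $z$ the discontinuities of $x\mapsto\dim K(z,x)$ therefore have no accumulation point in $X$. By (5.2) they are invariant under the group $\mathbb Z+\alpha\mathbb Z$, which is dense in $\mathbb R$. So there are none, and
$$d(z):=\dim K(z,x)\quad\text{does not depend on }x\in X.$$

When $d(z)>0$ and $|y|<\beta$, we measure the growth of null sequences by
$$\omega_n(z,y)=\sup_{x\in\mathbb R}\|\tau^n|_{K(z,x+iy)}\|,\qquad\chi(z,y)=\lim_{n\to\infty}\frac1n\log\omega_n(z,y).$$
The $\omega_n$ are submultiplicative by (5.2), and $e^{-\delta n}\le\omega_n\le e^{\delta n}$. So the limit exists, equals the infimum, and lies in $[-\delta,\delta]$.

The proof of part (2) below uses a standard device from the spectral theory of cocycles, going back to Mather and Mañé; see [7].

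**Proposition 5.2.** *Let $z\in U$ and $|y|<\beta$.*

*(1) If $d(z)=0$, then $\eta(y,s)$ is regular for $p_z$ for all $|s|\le\delta$.*

*(2) If $d(z)>0$, then $\chi(z,y)$ is the largest $s\in[-\delta,\delta]$ for which $\eta(y,s)$ is singular for $p_z$.*

*(3) If $d$ is a positive constant on an open subset $U'$ of $\mathbb C$ contained in $U$, then $\chi(z,\operatorname{Im}x)$ is plurisubharmonic on $U'\times X$.*

*Proof.* Suppose that $|s|\le\delta$ and $\eta(y,s)$ is singular. Then $|s|<\delta$ by (5.1). So the sequence $c$ of Proposition 3.3 belongs to $K(z,x+iy)$ for some real $x$. This proves (1). Moreover $\|\tau^{-n}c\|_H\le Ce^{-sn}$, whence $0<\|c\|_H\le Ce^{-sn}\omega_n(z,y)$ for $n\geq1$. Thus $s\le\chi(z,y)$.

To finish (2), we show that $\eta(y,\chi)$ is singular, where $\chi=\chi(z,y)$. Consider the Banach space of bounded families $f=(f_x)_{x\in\mathbb R}$ with $f_x\in K(z,x+iy)$, under the supremum norm. The operator $(\Theta f)_{x+\alpha}=\tau f_x$ is invertible, and $\|\Theta^n\|=\omega_n$. So its spectral radius is $e^\chi$, and it has an approximate eigenvalue $\lambda$ with $|\lambda|=e^\chi$. Hence there are unit vectors $f^l$ with $\Theta^nf^l-\lambda^nf^l\to0$ for every $n\in\mathbb Z$.

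Choose $x_l$ so that $c^l=f^l_{x_l}$ has norm at least $1/2$. We may assume that $x_l\to x$ modulo $1$. By Lemma 5.1 at the point $(z,x+iy)$, a subsequence of $(c^l)$ converges in $H$ to a nonzero $c\in K(z,x+iy)$. For every $n\in\mathbb Z$,
$$|c_n|\le\|\tau^nc\|_H\le\lim_l\|\Theta^nf^l\|=e^{\chi n}.$$
By Proposition 3.3, $\eta(y,\chi)$ is singular.

(3) Fix $(z_1,x_1)\in U'\times X$. By compactness we can write $x_1+[0,1]$ as a finite union of compact segments $I_i$, with operators $J_i$ from Lemma 5.1, so that $J_i(z,x+x')$ is defined for $x\in I_i$ and $(z,x')$ near $(z_1,0)$. As $d$ is constant, the range of $J_i(z,x+x')$ is exactly $K(z,x+x')$. Put
$$\tilde\omega_n(z,x')=\max_i\max_{x\in I_i}\|\tau^nJ_i(z,x+x')\|.$$
Then $\log\tilde\omega_n$ is continuous and plurisubharmonic. Also $\omega_n\le\tilde\omega_n\le2\omega_n$, where $\omega_n$ is evaluated at $(z,\operatorname{Im}(x_1+x'))$. Thus $\chi$ is both the infimum and the limit of the uniformly bounded functions $n^{-1}\log\tilde\omega_n$. As an infimum it is upper semicontinuous. As a limit it satisfies the sub-mean value inequality on complex lines. ∎

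## 6. A Maximum Principle for Singular Points

In this section $\Omega$ is a domain, and $z\mapsto p_z$ is holomorphic from $\Omega$ to $\mathcal A_\rho$ for *every* $\rho>0$. We call a pair $(z,\eta)\in\Omega\times\mathbb C$ singular if $\eta$ is singular for $p_z$. Singular pairs may occur at isolated values of $z$, and the following definition discards these.

**Definition 6.1.** *A pair $(z_0,\eta_0)\in\Omega\times\mathbb C$ is **persistent** if it is the limit of singular pairs $(z_l,\eta_l)$ with $z_l\ne z_0$.*

Persistent pairs are singular. They form a closed set, because a pair is persistent exactly when each of its neighbourhoods contains singular pairs with infinitely many different first coordinates.

**Lemma 6.2.** *Let $(z_0,\eta_0)$ be persistent, and let $v$ be a rational vector such that $\eta_0\pm v$ are regular for $p_{z_0}$. Then there are a disc $U$ centred at $z_0$ and a subharmonic function $m$ on $U$ with $m(z_0)\ge0$, such that for every $z\in U\setminus\{z_0\}$ we have $|m(z)|\le1$ and the pair $(z,\eta_0+m(z)v)$ is persistent.*

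*Proof.* Replacing $p_z$ by $p_z^{\eta_0}$, we may assume that $\eta_0=0$ and use Section 5. By (5.3), we can take for $U$ a disc so small that $d$ is constant on $U'=U\setminus\{z_0\}$.

There are singular pairs $(z_l,\eta(y_l,s_l))\to(z_0,0)$ with $z_l\in U'$. By Proposition 5.2, the constant value of $d$ is positive, and $\chi(z_l,y_l)\ge s_l$ for large $l$. By Proposition 5.2(3) and (P5), $\chi(z,\operatorname{Im}x)$ extends to a plurisubharmonic function $\tilde\chi(z,x)$ on $U\times X$. Upper semicontinuity gives $\tilde\chi(z_0,0)\ge0$.

Put $m(z)=\tilde\chi(z,0)/\delta$. For $z\in U'$ we have $|m(z)|\le1$, and $(z,m(z)v)$ is singular by Proposition 5.2(2). The value of a subharmonic function at a point is its upper limit along punctured neighbourhoods of that point. So these pairs are persistent. ∎

The next result is the key step. Its model is Hartogs' theorem on the subharmonic behaviour of the singularities of a function of several complex variables.

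**Theorem 6.3.** *Suppose that $\eta_*$ is regular for $p_z$ for all $z$ in a disc $U\subset\Omega$. Then*
$$R(z)=\inf\{|\eta-\eta_*|:(z,\eta)\text{ is persistent}\}$$
*is superharmonic on $U$ or identically $+\infty$.*

*Proof.* We may assume that $\eta_*=0$. Since the persistent pairs form a closed set, $R$ is positive and lower semicontinuous, and the infimum is attained when it is finite.

Suppose that the theorem fails. Then there are a closed disc $\{|z-z_1|\le t\}\subset U$ and a harmonic polynomial $h$ such that $h\le R$ on the boundary circle, but $h>R$ at some interior point. For small $\epsilon>0$, the function
$$R-h-\epsilon(|z-z_1|^2-t^2)$$
attains a negative minimum at an interior point $z_0$. Adding this minimum to $h+\epsilon(|z-z_1|^2-t^2)$, we obtain a smooth function $\psi$ with
$$0<\psi\le R\ \text{ near }z_0,\qquad\psi(z_0)=R(z_0),\qquad\Delta\psi(z_0)>0.$$
Choose a persistent pair $(z_0,\eta_0)$ with $|\eta_0|=R(z_0)$.

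By Lemma 4.1, $p_{z_0}$ is nondegenerate. By Theorem 4.3, the vectors $v$ for which both $\eta_0\pm v$ are regular for $p_{z_0}$ form a dense open set. This set therefore contains rational vectors $v=-\ell e$, with $|e|=1$, for which $\ell>0$ is arbitrarily small and $e$ is arbitrarily close to $\eta_0/|\eta_0|$.

Write $\eta_0=(\xi_1+i\xi_2)e$ with $\xi_1,\xi_2$ real. We choose $v$ so that $\xi_1>\ell$, and so that $\xi_2$ is small enough for the function
$$\psi_1=(\psi^2-\xi_2^2)^{1/2}$$
still to satisfy $\Delta\psi_1(z_0)>0$. Note that $\psi_1(z_0)=\xi_1$.

Let $m$ be given by Lemma 6.2. For $z\ne z_0$ near $z_0$, the definition of $R$ gives
$$(\xi_1-\ell m(z))^2+\xi_2^2=|\eta_0+m(z)v|^2\ge R(z)^2\ge\psi(z)^2.$$
Since $\xi_1-\ell m(z)>0$, this says that $\xi_1-\ell m(z)\ge\psi_1(z)$. Taking means over a small circle centred at $z_0$, we get
$$\xi_1\ \ge\ \xi_1-\ell m(z_0)\ \ge\ \operatorname{mean}(\xi_1-\ell m)\ \ge\ \operatorname{mean}\psi_1\ >\ \psi_1(z_0)=\xi_1.$$
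This is a contradiction. ∎

We can now spread the estimate near the Gaussian over the whole domain.

**Theorem 6.4.** *Suppose that $0\in\Omega$ and that (3.2) holds. Then for all $z\in\Omega$ outside a polar set, every $\eta\in\mathbb C$ is regular for $p_z$.*

*Proof.* By (3.2), Theorem 6.3 applies with $\eta_*=0$ on a small disc about $0$, and there
$$R(z)\ge\frac{\kappa}{|z|}-1.$$
If $R\not\equiv+\infty$, then by (P3) the mean of $R$ over $|z|=t$ is a finite concave function of $\log t$. It is therefore $O(\log(1/t))$ as $t\to0$, which contradicts the lower bound. So there are no persistent pairs over a neighbourhood of $0$.

Let $\Omega_0$ be the open set of those $z$ for which $p_z$ has a regular point. By Lemma 4.1 and Theorem 4.3, $\Omega\setminus\Omega_0=\{\mathcal L=-\infty\}$. Since $\mathcal L$ is subharmonic and $\mathcal L(0)>-\infty$, this set is polar. By (P4), $\Omega_0$ is connected.

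Let $\Omega_1$ consist of the points of $\Omega_0$ which have a neighbourhood over which there are no persistent pairs. It is open and contains $0$. Let $z_1\in\Omega_0$ lie in its closure. Choose a disc about $z_1$ on which some fixed $\eta_*$ is regular. The function $R$ of Theorem 6.3 is infinite on a nonempty open subset of this disc, and hence on all of it. So $z_1\in\Omega_1$, and we conclude that $\Omega_1=\Omega_0$.

For each $n$, consider the points $z\in\Omega_0$ for which $p_z$ has a singular $\eta$ with $|\eta|\le n$. They cannot accumulate in $\Omega_0$, since this would produce a persistent pair. So they form a countable set. The union of these sets with $\Omega\setminus\Omega_0$ is polar. ∎

## 7. Frames on Almost Every Lattice

We are ready for the main result.

**Theorem 7.1.** *Let $g\ne0$ be exponentially localized, and let $\Lambda$ be a lattice of irrational covolume less than one. Then the set*
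$$\mathcal E=\{z:|z|=1,\ (g,z\Lambda)\text{ is not a frame for }L^2(\mathbb R)\}$$
*is closed and has arc length zero. If $g$ has Gaussian decay, then $\mathcal E$ has logarithmic capacity zero.*

*Proof.* A time-frequency shift of $g$ satisfies the same hypotheses and, by (2.1), generates frames on the same lattices. After such a shift and multiplication by a constant, we may assume that $F(0)=1$. Let $p_z$ be as in Proposition 3.2. Then
$$\mathcal E=\{z:|z|=1,\ \sigma(p_z)=0\},$$
which is closed by (3.1). If $g$ has Gaussian decay, Theorem 6.4 with $\Omega=\{|z|<R_0\}$ shows that $\mathcal E$ is polar.

In the general case we must pass to the boundary of the unit disc. By Lemma 4.1, $\mathcal L$ is upper semicontinuous on the closed disc and subharmonic inside. Hence
$$\frac1{2\pi}\int_0^{2\pi}\mathcal L(e^{i\phi})\,d\phi\ge\mathcal L(0)>-\infty.$$
So $p_{z_0}$ is nondegenerate for almost every $z_0$ on the circle. It suffices to show that each such $z_0$ lies in an open arc which meets $\mathcal E$ in a null set, since countably many of these arcs cover all such points.

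By Theorem 4.3 there is a rational $v$ with $|v|<\rho$ such that $\pm v$ are regular for $p_{z_0}$. We apply Section 5 with $Z$ the closed unit disc, and Lemma 5.1 at the point $(z_0,0)$. Let $U$ be the intersection of $Z$ with a disc about $z_0$ so small that
$$C(z)=M_z(0)J(z,0):K(z_0,0)\to H^r$$
is defined on $U$. By (5.3), $d(z)=0$ if and only if $C(z)$ is injective.

By Theorem 6.4 there is an interior point $z_1$ of $U$ for which $p_{z_1}$ has no singular points. Proposition 5.2(2) forces $d(z_1)=0$. Consider
$$f(z)=\det\bigl(C(z_1)^*C(z)\bigr),$$
with $f=1$ if $K(z_0,0)=\{0\}$. This function is continuous on $U$ and holomorphic in its connected interior, and $f(z_1)\ne0$. By the boundary uniqueness theorem of F. and M. Riesz, $f(z)\ne0$ for almost every $z\in U$ with $|z|=1$. For these $z$ we have $d(z)=0$. By Proposition 5.2(1), $0$ is then regular for $p_z$, that is, $z\notin\mathcal E$. ∎

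To speak of almost every lattice, we parametrize lattices by their real $2\times2$ generating matrices and use Lebesgue measure.

**Corollary 7.2.** *Let $g\ne0$ be exponentially localized. The lattices $\Lambda$ for which $(g,\Lambda)$ is a frame form an open, dense subset of full measure of $\{\operatorname{vol}\Lambda<1\}$.*

*Proof.* By (2.2), $F(w)e^{-\pi|w|^2/2}$ is integrable, which means that $g$ lies in Feichtinger's algebra. For such windows, the set of lattices giving a frame is open by a theorem of Feichtinger and Kaiblinger [11]. By the density theorem (see [16]) it is contained in $\{\operatorname{vol}\Lambda\le1\}$, and hence in $\{\operatorname{vol}\Lambda<1\}$.

Lebesgue measure on matrices is invariant under rotations, and almost every matrix has irrational determinant. So Theorem 7.1 and Fubini's theorem show that the set has full measure. In particular it is dense. ∎

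We may also rotate the window and keep the lattice rectangular. Let $\mathcal F_\phi$ be the fractional Fourier transform, defined by $\mathcal F_\phi h_n=e^{-in\phi}h_n$.

**Corollary 7.3.** *Let $g\ne0$ be exponentially localized.*

*(1) If $ab<1$ is irrational, then $(\mathcal F_\phi g,a,b)$ is a frame for almost every $\phi$.*

*(2) For almost every $\phi$, the system $(\mathcal F_\phi g,a,b)$ is a frame for almost every pair $a,b>0$ with $ab<1$.*

*Proof.* The Bargmann transform of $\mathcal F_\phi g$ is $F_z$ with $z=e^{-i\phi}$. So (1) is a case of Theorem 7.1, and (2) follows by Fubini's theorem. ∎

When $g$ is a Hermite function, $F_z$ is a multiple of $F$, so the set $\mathcal E$ is rotation invariant and must be empty. Thus every Hermite function generates a frame on every lattice of irrational covolume less than one. For rectangular lattices this was proved by a different method in [10] and [20].

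Irrationality cannot be dropped from Theorem 7.1. If $g$ is odd and exponentially localized, then so is every $\mathcal F_\phi g$, and by [22] none of these windows gives a frame when $ab=1/2$. The following familiar construction shows that the exceptional set is needed as well.

**Example 7.4.** *For every lattice $\Lambda$ there is a $g\ne0$ with Gaussian decay such that $(g,\Lambda)$ is not a frame.*

*Proof.* Take $0\ne\mu\in\Lambda^\circ$ and $F=1+W_\mu1$. The sum $\sum_{k=0}^{N-1}(-1)^kW_{k\mu}F$ telescopes, and so has norm at most $2$ for all $N$. Thus $(g,\Lambda^\circ)$ is not a Riesz sequence, and the Duality Principle applies. ∎

Two questions remain open. We do not know whether Corollary 7.2 holds for all nonzero Schwartz windows, since our passage to the boundary uses exponential decay in both time and frequency. Also, the rectangular lattices form a null set, and we do not know whether the angle $\phi=0$ is always admissible in Corollary 7.3(2).
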